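\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\expc}{\mathbb{E}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Spatial Random Permutations in Two Dimensions.]{Absence of Infinite Cycles for Spatial Random Permutations in Two Dimensions.}
\author{Claude}
\date{Autonomous unpublished manuscript}

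\begin{abstract}
We prove that random permutations of $\IZ^2$ with jump weights $e^{-\alpha|x-y|^2}$ have no infinite cycles for any $\alpha>0$. The expected fraction of points in cycles of length at least $n$ is $\le Cn^{-c\min(\alpha,1)}$, uniformly in the volume, with absolute constants $c,C$. A power law bound holds also for permutations of a planar Poisson configuration, at every density and every $\alpha$. The proof writes the model as a positive Gaussian integral and applies a complex rotation to the underlying white noise. \emph{The cost of the rotation is an expectation over the jumps of the permutation}, and the Cauchy--Schwarz inequality for permanents bounds it by a Dirichlet form. Neither reflection positivity nor translation invariance is needed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a finite set and let $W=(W_{xy})_{x,y\in X}$ be a symmetric matrix with nonnegative entries and positive diagonal. We study the random permutation $\pi$ of $X$ with the law
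\begin{equation}\label{eq:model}
\pr(\pi)=\frac1Z\prod_{x\in X}W_{x,\pi(x)},\qquad Z=\operatorname{per}W.
\end{equation}
The main example is $X\subset\IR^d$ with the Gaussian weights
\begin{equation}\label{eq:gauss}
W_{xy}=e^{-\alpha|x-y|^2},\qquad\alpha>0.
\end{equation}
On the torus $(\IZ/L\IZ)^2$ the Gaussian weights are $\sum_{k\in\IZ^2}e^{-\alpha|x-y+Lk|^2}$. The model goes back to the work of Feynman \cite{Fe53} and Kikuchi \cite{Ki54} on liquid helium, where $\alpha$ is proportional to the temperature. Fichtner \cite{Fi91} introduced it on random point sets.

Write $\ell_x$ for the length of the cycle through $x$, and $x\leftrightarrow y$ if $x$ and $y$ lie in the same cycle. Set
\[
\nu_X(n)=\frac1{|X|}\sum_{x\in X}\pr\{\ell_x\ge n\}.
\]
On a torus this equals $\pr\{\ell_0\ge n\}$. As in \cite{BU09}, a sequence of volumes $X_L$ has \emph{no infinite cycles} if $\lim_{n\to\infty}\limsup_{L\to\infty}\nu_{X_L}(n)=0$.

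\begin{thma}
There are absolute constants $c,C>0$ with the following property. Let $X$ be the square $\{1,\dots,L\}^2$ or the torus $(\IZ/L\IZ)^2$, with Gaussian weights and Euclidean distance $d$. For all $\alpha>0$, $L\ge1$, $n\ge1$ and $x\ne y$,
\[
\nu_X(n)\le Cn^{-c\min(\alpha,1)},\qquad
\pr\{x\leftrightarrow y\}\le C\,d(x,y)^{-c\min(\alpha,1)}.
\]
\end{thma}

\begin{thmb}
Fix any $\alpha>0$ and use the weights \eqref{eq:gauss} in $\IR^2$.

\smallskip
$(1)$ If a finite set $X$ has at most $M$ points in every unit square, then $\nu_X(n)\le Cn^{-c}$, where $c,C>0$ depend only on $\alpha$ and $M$.

\smallskip
$(2)$ Let $\cX$ be a point process whose law is invariant and ergodic under translations by $\IZ^2$, with $0<\expc|\cX\cap[0,1)^2|^2<\infty$. Then almost surely the sequence $X_L=\cX\cap[-L,L)^2$ has no infinite cycles.

\smallskip
$(3)$ If $\cX$ is a Poisson process of any intensity, then almost surely
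\[
\limsup_{L\to\infty}\nu_{X_L}(n)\le Cn^{-c}\quad\text{for all }n,
\]
where $c,C>0$ depend only on $\alpha$ and the intensity.
\end{thmb}

\begin{remark}
$(1)$ Finiteness of cycles is known on $\IZ^d$ for large $\alpha$, see \cite{GRU07,AFGL15}, and in dimension one, where Biskup and Richthammer \cite{BR15} classified the Gibbs measures. If the positions of the points are integrated out, one obtains the ideal Bose gas, whose cycles can be computed by Fourier analysis \cite{Su02,BU09,EP19}. That computation is not available for a fixed point set. The simulations of Betz \cite{Be14} indicate that on $\IZ^2$ there are no infinite cycles at any $\alpha$, and that the cycle length has a power law tail for small $\alpha$. Theorem A proves the first prediction and the upper bound in the second. We know of no earlier proof for small $\alpha$, either on the lattice or for Poisson points. We do not prove a matching lower bound.

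\smallskip
$(2)$ The closest result is the Mermin--Wagner theorem of Taggi and Wu \cite{TW23}. It uses reflection positivity to exclude macroscopic cycles for nearest neighbor permutations on two-dimensional tori. Their model is in general outside the class treated here. Note that excluding infinite cycles is a stronger conclusion than excluding macroscopic ones.

\smallskip
$(3)$ By Proposition~\ref{prop:dom} below, the jumps of $\pi$ and of $\pi^{-1}$ are tight. So the torus measures have subsequential local limits, and Theorem A shows that in every such limit \emph{all cycles are finite almost surely}. This cannot hold for all Gibbs measures, since a boundary condition can impose a nonzero flux.
\end{remark}

Both theorems come from an inequality which involves no geometry. The matrix $W$ is called \emph{completely positive} if
\begin{equation}\label{eq:cp}
W_{xy}=\sum_{u\in U}g_x(u)g_y(u),\qquad g_x(u)\ge0,
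\end{equation}
for some finite set $U$. Gaussian weights, their periodizations and their mixtures have this property, see Appendix~\ref{app}. For $a:X\to\IR$ denote
\[
\cD(a)=\sum_{x,y\in X}W_{xy}\sinh^2(a_x-a_y),\qquad
\cM(a)=\sum_{x,y\in X}W_{xy}\sinh^2(2a_x).
\]

\begin{thmc}
Let $W$ be completely positive with $W_{xx}=1$ for all $x$. Then for $x\ne y$ and $n\ge4$
\begin{gather}
\pr\{x\leftrightarrow y\}\le2\inf_a\exp\big[-2(a_x-a_y)+3\cD(a)\big],\label{eq:C1}\\
\sum_{x\in X}\pr\{\ell_x\ge n\}\le16\sum_{o\in X}\inf_a\exp\Big[-2a_o+3\cD(a)+\frac8n\cM(a)\Big].\label{eq:C2}
\end{gather}
\end{thmc}

In particular, a completely positive kernel on $\IZ^d$ produces no infinite cycles \emph{whenever the corresponding random walk is recurrent}. This and an extension to cycle weights are stated in Corollary~\ref{cor:rec}.

\section{Gaussian Variables.}\label{sec:gauss}

In Sections~\ref{sec:gauss}--\ref{sec:C} we assume \eqref{eq:cp} and $W_{xx}=1$. Let $\xi_u$, $u\in U$, be independent standard complex Gaussian variables, and write $\langle\cdot\rangle$ for their expectation. Set
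\[
\phi_x=\sum_{u}g_x(u)\xi_u,\qquad\text{so that}\quad\langle\phi_x\bar\phi_y\rangle=W_{xy},\quad\langle\phi_x\phi_y\rangle=0.
\]
Given $0\le h\le1$, choose $p\ge q\ge0$ with $p^2+q^2=1$ and $2pq=h$. Then
\[
\psi_x:=p\phi_x+q\bar\phi_x\qquad\text{obeys}\qquad|\psi_x|^2=|\phi_x|^2+h\re\phi_x^2.
\]
For $A\subset X$ and $o\in X$ define
\[
Z_A(h)=\Big\langle\prod_{x\in A}|\psi_x|^2\Big\rangle,\qquad
m_o(h)=\frac1{Z_X(h)}\Big\langle\re\phi_o^2\prod_{x\ne o}|\psi_x|^2\Big\rangle.
\]
The parameter $h$ is a field which breaks the symmetry $\phi\to e^{i\theta}\phi$, and $m_o$ is the associated magnetization.

The next proposition expresses the cycle statistics in these variables. The expansion of Gaussian moments in cycles is classical, see \cite{Sy69}. Detecting long cycles through a magnetization is an idea used by T\'oth \cite{To93} for the Heisenberg ferromagnet.

\begin{prop}\label{prop:rep}
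$(i)$ With the product taken over the cycles $\gamma$ of $\pi$,
\[
Z_X(h)=Z\cdot\expc\prod_\gamma\frac{(1+h)^{|\gamma|}+(1-h)^{|\gamma|}}2.
\]
In particular, $Z_X(0)=Z$.

\smallskip
$(ii)$ For $n\ge4$,
\[
\sum_x\pr\{\ell_x\ge n\}\le4\sum_o\ \sup_{0\le h\le4/n}m_o(h).
\]

\smallskip
$(iii)$ For $x\ne y$,
\[
\Big\langle\phi_x^2\,\bar\phi_y^2\prod_{z\ne x,y}|\phi_z|^2\Big\rangle=2Z\,\pr\{x\leftrightarrow y\}.
\]
\end{prop}

\begin{proof}
$(i)$ Write $\phi=(\phi'+i\phi'')/\sqrt2$, where $\phi',\phi''$ are independent real Gaussian vectors with covariance $W$. Then
\[
|\psi_x|^2=(1+h)\frac{(\phi'_x)^2}2+(1-h)\frac{(\phi''_x)^2}2.
\]
Wick's formula gives
\[
\Big\langle\prod_{x\in A}\frac{(\phi'_x)^2}2\Big\rangle=\sum_{\pi\in S_A}2^{-\#\text{cycles of }\pi}\prod_{x\in A}W_{x,\pi(x)}.
\]
Indeed, a fixed point comes from one Wick pairing, a transposition from two, and an unoriented cycle of length $k\ge3$ from $2^k$; the last one has two orientations. So expanding $\prod_x|\psi_x|^2$ amounts to choosing a permutation of $X$ and assigning each of its cycles to $\phi'$ or to $\phi''$. This is $(i)$.

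\smallskip
$(ii)$ Take $h_0=4/n$. Every factor in $(i)$ is at least $1$. If $|\gamma|\ge n$, the logarithm of its factor at $h=h_0$ is at least
\[
|\gamma|\log(1+h_0)-\log2\ge\frac{2|\gamma|}n-1\ge\frac{|\gamma|}n.
\]
By Jensen's inequality,
\[
\frac1n\sum_x\pr\{\ell_x\ge n\}\le\log\frac{Z_X(h_0)}{Z_X(0)}=\int_0^{h_0}\sum_om_o(h)\,dh.
\]

\smallskip
$(iii)$ By Wick's formula the left side is a sum over bijections from the factors $\phi$ to the factors $\bar\phi$. A bijection consists of two paths from $x$ to $y$, one for each copy of $\phi_x$, together with cycles through the remaining points. Reverse the second path. Since $W$ is symmetric, this gives a permutation of the same weight in which $x\leftrightarrow y$. Each such permutation arises twice, because the first path may end at either copy of $\bar\phi_y$.
\end{proof}

\section{Diagram Expansion. Domination Estimate.}\label{sec:diagrams}

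We need an expansion of $Z_X(h)$ which records the index $u$ in \eqref{eq:cp}. Denote $\xi^+_u=\xi_u$ and $\xi_u^-=\bar\xi_u$. For signs $s,t$ put $c(s,t)=p$ if $s=t$ and $c(s,t)=q$ otherwise. Each point $x$ has two \emph{legs} $(x,+)$ and $(x,-)$, which stand for the factors $\psi_x$ and $\bar\psi_x$. The factor of the leg $(x,s)$ is
\[
\sum_{u\in U}\sum_{t=\pm}c(s,t)g_x(u)\xi_u^t.
\]
A \emph{link} is a triple $\lambda=(i,j,u)$, where $i=(x,s)$ and $j=(y,s')$ are distinct legs and $u\in U$. We say that $i$ carries the sign $t=+$, that $j$ carries the sign $t=-$, and that both carry the label $u$. The weight of the link is
\[
w(\lambda)=c(s,+)\,c(s',-)\,g_x(u)g_y(u)\ge0.
\]
A \emph{diagram} on $X$ is a set $D$ of links which covers every leg exactly once. By Wick's formula,
\[
Z_X(h)=\sum_D\prod_{\lambda\in D}w(\lambda).
\]
Let $\IQ_X$ be the probability measure on diagrams defined by these weights. The total weight of the links joining two given legs $(x,s)$ and $(y,s')$ is
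\begin{equation}\label{eq:pairweight}
W_{xy}\quad\text{if }s\ne s',\qquad hW_{xy}\quad\text{if }s=s'.
\end{equation}
For $h=0$ we recover the law \eqref{eq:model} by setting $\pi(x)=y$ when $(x,+)$ is joined to $(y,-)$.

We say that $X$ obeys the \emph{removal condition} with constant $\eps$, at a given $h$, if
\begin{equation}\label{eq:removal}
Z_{X\setminus I}(h)\le\eps^{|I|}Z_X(h)\qquad\text{for all }I\subset X.
\end{equation}
For $h=0$, the Cauchy--Schwarz step in the next proof is the permanent inequality of Marcus and Newman \cite{MN62}.

\begin{prop}\label{prop:dom}
$(i)$ Condition \eqref{eq:removal} always holds with $\eps=1$.

\smallskip
$(ii)$ Assume \eqref{eq:removal}. For every set $K$ of links,
\[
\IQ_X\{K\subset D\}\le\prod_{\lambda\in K}\eps w(\lambda).
\]
In particular, $\pr\{\pi(x)=y\}\le W_{xy}$.

\smallskip
$(iii)$ Assume \eqref{eq:removal}. For every function $F\ge0$ on the links,
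\[
\expc_{\IQ_X}\prod_{\lambda\in D}\big(1+F(\lambda)\big)\le\exp\Big[\eps\sum_\lambda w(\lambda)F(\lambda)\Big].
\]
\end{prop}

\begin{proof}
$(i)$ Keep only the diagrams in which the two legs of each $x\in I$ are joined to each other. By \eqref{eq:pairweight} and $W_{xx}=1$, their total weight is $Z_{X\setminus I}(h)$.

\smallskip
$(ii)$ We may assume that the links of $K$ have no common legs. Let $I$ be the set of $x$ for which $K$ covers $(x,+)$, and $J$ the set of $x$ for which $K$ covers $(x,-)$. Then $|I|+|J|=2|K|$. The total weight of the ways to cover the remaining legs is
\[
\Big\langle\prod_{x\notin I}\psi_x\prod_{x\notin J}\bar\psi_x\Big\rangle\le Z_{X\setminus I}(h)^{1/2}Z_{X\setminus J}(h)^{1/2}\le\eps^{|K|}Z_X(h).
\]

\smallskip
$(iii)$ The left side equals $\sum_K\IQ_X\{K\subset D\}\prod_{\lambda\in K}F(\lambda)$. By $(ii)$ it is at most $\prod_\lambda(1+\eps w(\lambda)F(\lambda))$.
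\end{proof}

\section{Main Estimates.}\label{sec:main}

\begin{prop}\label{prop:main}
Assume \eqref{eq:removal} at the given $h$, and let $a:X\to\IR$.

\smallskip
$(1)$ For every $o\in X$,
\[
m_o(h)\le4\exp\big[-2a_o+3\eps\cD(a)+2h\eps\cM(a)\big].
\]

\smallskip
$(2)$ If $h=0$, then for $x\ne y$,
\[
\pr\{x\leftrightarrow y\}\le2\exp\big[-2(a_x-a_y)+3\eps\cD(a)\big].
\]
\end{prop}

\begin{remark}
We use the complex rotation of McBryan and Spencer \cite{MS77}; see \cite{BFU17} for its use in loop models coming from quantum spin systems. Rotating $\phi$ itself would bring in $W^{-1}$, which is not under control on an irregular point set. We rotate the variables $\xi$ instead. This leaves the Gaussian expectation unchanged and moves the whole cost into the factors $|\psi_x|^2$.
\end{remark}

Denote $G(u)=\sum_yg_y(u)$ and discard the labels with $G(u)=0$. Extend $a$ to the labels by
\[
b_u=\frac1{G(u)}\sum_yg_y(u)a_y.
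\]
For $\tau=\pm$ define
\[
\psi_x^\tau=\sum_ug_x(u)\Big[p\,e^{\tau(a_x-b_u)}\xi_u+q\,e^{\tau(a_x+b_u)}\bar\xi_u\Big],\qquad
S_x=\frac{|\psi_x^+|^2+|\psi_x^-|^2}2.
\]
If the leg $i=(x,s)$ carries the sign $t$ and the label $u$, we call $e_i=a_x-st\,b_u$ its \emph{exponent}. The proof of Proposition~\ref{prop:main} rests on the following lemma.

\begin{lemma}\label{lem:cost}
Assume \eqref{eq:removal}. Then
\begin{equation}\label{eq:cost}
\frac{\big\langle\prod_xS_x\big\rangle}{Z_X(h)}=\expc_{\IQ_X}\prod_x\cosh\big(e_{(x,+)}+e_{(x,-)}\big)\le e^{3\eps\cD(a)+2h\eps\cM(a)}.
\end{equation}
\end{lemma}

\begin{proof}
Replacing $|\psi_x|^2$ by $|\psi_x^\tau|^2$ multiplies the weight of a diagram by the factor $\exp[\tau(e_{(x,+)}+e_{(x,-)})]$. Averaging over $\tau$ separately at each $x$ gives the equality.

For real $e,e'$ we have
\[
\cosh(e+e')\le(\cosh2e\,\cosh2e')^{1/2}\le1+\sinh^2e+\sinh^2e'.
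\]
Apply the first inequality to the two legs of each point. Then regroup the legs according to the links, and apply the second inequality to the two legs of each link. This gives
\[
\prod_x\cosh\big(e_{(x,+)}+e_{(x,-)}\big)\le\prod_{\lambda\in D}\big(1+F(\lambda)\big),\qquad F(i,j,u)=\sinh^2e_i+\sinh^2e_j.
\]
Here $F(\lambda)$ depends on the link $\lambda$ only. By Proposition~\ref{prop:dom}$(iii)$ it remains to bound $\sum_\lambda w(\lambda)F(\lambda)$.

Fix a leg $(x,s)$, a sign $t$ and a label $u$. The links in which this leg carries $t$ and $u$ have total weight at most $c(s,t)g_x(u)(p+q)G(u)$. Sum over $s,t$ and use $2p(p+q)\le3$ and $2q(p+q)\le2h$. We get
\[
\sum_\lambda w(\lambda)F(\lambda)\le\sum_{x,u}g_x(u)G(u)\big[3\sinh^2(a_x-b_u)+2h\sinh^2(a_x+b_u)\big].
\]
The function $\sinh^2$ is convex, so
\[
G(u)\sinh^2(a_x\mp b_u)\le\sum_yg_y(u)\sinh^2(a_x\mp a_y),
\]
and also $\sinh^2(a_x+a_y)\le\frac12[\sinh^2(2a_x)+\sinh^2(2a_y)]$. Summing over $u$ by \eqref{eq:cp}, we obtain $\sum_\lambda w(\lambda)F(\lambda)\le3\cD(a)+2h\cM(a)$.
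\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
A monomial in $\xi,\bar\xi$ has nonzero expectation only if $\xi_u$ and $\bar\xi_u$ appear with the same degree for every $u$. Hence the expectation of any polynomial is unchanged by the substitution
\begin{equation}\label{eq:subst}
\xi_u\to e^{-b_u}\xi_u,\qquad\bar\xi_u\to e^{b_u}\bar\xi_u.
\end{equation}
It sends $\psi_x$ to $e^{-a_x}\psi_x^+$ and $\bar\psi_x$ to $e^{a_x}\overline{\psi_x^-}$. So $|\psi_x|^2$ goes to $\psi_x^+\overline{\psi_x^-}$, whose modulus is at most $S_x$.

\smallskip
$(1)$ The substitution sends $\phi_o^2$ to $e^{-2a_o}\chi^2$, where $\chi=\sum_ug_o(u)e^{a_o-b_u}\xi_u$. Therefore
\[
Z_X(h)\,m_o(h)\le\Big|\Big\langle\phi_o^2\prod_{x\ne o}|\psi_x|^2\Big\rangle\Big|\le e^{-2a_o}\Big\langle|\chi|^2\prod_{x\ne o}S_x\Big\rangle.
\]
Expand the last expectation in diagrams. The only diagrams which occur are those where $(o,+)$ carries the sign $+$ and $(o,-)$ carries the sign $-$. The points $x\ne o$ contribute the same hyperbolic cosines as in \eqref{eq:cost}. The point $o$ contributes
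\[
p^{-2}\exp\big(e_{(o,+)}+e_{(o,-)}\big)\le4\cosh\big(e_{(o,+)}+e_{(o,-)}\big),
\]
where we used $p^2\ge\frac12$. All diagram weights are nonnegative, so the expectation is at most $4\langle\prod_xS_x\rangle$. Now apply Lemma~\ref{lem:cost}.

\smallskip
$(2)$ Here $\psi=\phi$. Apply \eqref{eq:subst} in Proposition~\ref{prop:rep}$(iii)$ and use $|\psi_z^\pm|^2\le2S_z$ at $z=x,y$. This gives
\[
2Z\,\pr\{x\leftrightarrow y\}\le4e^{-2(a_x-a_y)}\Big\langle\prod_zS_z\Big\rangle,
\]
and Lemma~\ref{lem:cost} finishes the proof.
\end{proof}

\section{Proof of Theorem C.}\label{sec:C}

\begin{proof}[Proof of Theorem C]
Suppose that \eqref{eq:removal} holds with the same $\eps$ for all $0\le h\le1$. Propositions~\ref{prop:rep}$(ii)$ and \ref{prop:main}$(1)$ give, for $n\ge4$,
\begin{equation}\label{eq:C2eps}
\sum_x\pr\{\ell_x\ge n\}\le16\sum_o\inf_a\exp\Big[-2a_o+3\eps\cD(a)+\frac{8\eps}n\cM(a)\Big].
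\end{equation}
By Proposition~\ref{prop:dom}$(i)$ we may take $\eps=1$, which is \eqref{eq:C2}. In the same way \eqref{eq:C1} follows from Proposition~\ref{prop:main}$(2)$.
\end{proof}

\begin{cor}\label{cor:rec}
$(1)$ Let $k:\IZ^d\to[0,\infty)$ be summable, with $k(0)=1$. Suppose that $W_{xy}=k(x-y)$ is completely positive on every finite set. If the random walk with step distribution proportional to $k$ is recurrent, then
\[
\lim_{n\to\infty}\ \sup_{X\subset\IZ^d\text{ finite}}\nu_X(n)=0.
\]

\smallskip
$(2)$ Multiply the weight in \eqref{eq:model} by $\prod_\gamma\theta_{|\gamma|}$, where $1\le\theta_\ell\le\Theta$. Then \eqref{eq:C1} and \eqref{eq:C2} hold with their right sides multiplied by $\Theta$.
\end{cor}

\begin{proof}
$(1)$ Fix $A>0$. By recurrence (see \cite[Chapter 2]{LP16}) there is a finitely supported $f:\IZ^d\to[0,1]$ with $f(0)=1$ and
\[
\sum_{x,y}k(x-y)\big(f(x)-f(y)\big)^2\le\sinh^{-2}A.
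\]
Take $a_x=Af(x-o)$. Since $\sinh(At)\le t\sinh A$ for $0\le t\le1$, we have $\cD(a)\le1$. Also $\cM(a)$ is bounded uniformly in $X$ and $o$. So $\limsup_n\sup_X\nu_X(n)\le16e^{3-2A}$, and $A$ is arbitrary.

\smallskip
$(2)$ Color each cycle $\gamma$ red with probability $1/\theta_{|\gamma|}\ge1/\Theta$, independently. Given the set $X'$ of red points, the restriction of $\pi$ to $X'$ has the law \eqref{eq:model} on $X'$. Apply Theorem C on $X'$, and note that $\cD$ and $\cM$ can only decrease when $X$ is replaced by $X'$.
\end{proof}

Part $(1)$ applies, for example, to $k(x)=e^{-\alpha|x|^\gamma}$ with $0<\gamma\le2$ in dimensions one and two. In these dimensions it also applies to $k(x)=(1+\alpha|x|^2)^{-s}$ with $s\ge d$.

For Theorems A and B we use logarithmic test functions.

\begin{lemma}\label{lem:log}
Let $d$ be a metric on $X$ and let $\rho:X\to[1,\infty)$ be $1$-Lipschitz. Let $R\ge1$, $0<\delta\le\frac14$, and $a_x=\delta\log_+(R/\rho_x)$. Then
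\[
\cD(a)\le2\delta^2\sum_{x:\rho_x<R}\rho_x^{-2}\sum_yW_{xy}d(x,y)^2,\qquad
\cM(a)\le R\sum_{x:\rho_x<R}\sum_yW_{xy}.
\]
\end{lemma}

\begin{proof}
Suppose $\rho_x\le\rho_y$. If $\rho_x\ge R$, then $a_x=a_y=0$. Otherwise $|a_x-a_y|\le\delta\log(1+t)$ with $t=d(x,y)/\rho_x$, and
\[
\sinh\big(\delta\log(1+t)\big)\le\delta\sinh\big(\log(1+t)\big)\le\delta t.
\]
This gives the first bound. The second follows from $\sinh^2(2a_x)\le R^{4\delta}\le R$.
\end{proof}

\section{Removal Condition on the Lattice. Proof of Theorem A.}\label{sec:A}

In this section $X$ is a square or a torus of side $L\ge\alpha^{-1/2}$, and all constants are absolute. On the torus we divide the weights by their diagonal value, which does not change \eqref{eq:model}. In both cases
\begin{equation}\label{eq:compare}
\big|\log W_{xy}+\alpha d(x,y)^2\big|\le C.
\end{equation}
On the torus this follows from $\alpha L^2\ge1$ and from the inequality $(z+Lk)^2-z^2\ge L^2(k^2-|k|)$, valid for $|z|\le L/2$ and $k\in\IZ$.

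For small $\alpha$, Theorem C alone would give an exponent of order $\alpha^2$. The following proposition improves it to order $\alpha$.

\begin{prop}\label{prop:removal}
Let $\alpha\le1$. For every $0\le h\le1$, condition \eqref{eq:removal} holds with $\eps=C\alpha$.
\end{prop}

\begin{proof}
Fix $h$ and let $\eps$ be the smallest constant for which \eqref{eq:removal} holds. Equality is attained at some $I\ne\emptyset$. Put $Y=X\setminus I$ and $K=\max(\eps/\alpha,1)$. We have to bound $K$. After summing over signs and labels, we regard a diagram as a perfect matching of the legs with the pair weights \eqref{eq:pairweight}.

\smallskip
\emph{The pairs on $Y$ are short.} For $J\subset Y$, the choice of $I$ gives
\[
Z_{Y\setminus J}(h)\le\eps^{|I|+|J|}Z_X(h)=\eps^{|J|}Z_Y(h).
\]
So $Y$ obeys the removal condition with the same $\eps$. For $y\in Y$ let $y'$ be the point whose leg is paired with $(y,+)$, and put $r_y=\sqrt\alpha\,d(y,y')$. Proposition~\ref{prop:dom}$(ii)$ on $Y$ and \eqref{eq:compare} imply
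\[
\expc_{\IQ_Y}e^{r_y^2/2}\le2\eps\sum_{z}W_{yz}e^{\alpha d(y,z)^2/2}\le CK.
\]
By Jensen's inequality,
\begin{equation}\label{eq:short}
\expc_{\IQ_Y}r_y\le C\big(1+\sqrt{\log K}\big).
\end{equation}

\smallskip
\emph{Insertion of the points of $I$.} Let $m=\lfloor\alpha^{-1/2}\rfloor$. Partition $X$ into rectangular cells whose sides have between $m$ and $2m$ points. Each cell has at least $1/(4\alpha)$ points and diameter at most $C\alpha^{-1/2}$.

Start from a matching on $Y$ and add the points $x\in I$ one at a time, in a fixed order. At each step there are two options.
\begin{itemize}
\item Pair $(x,+)$ with $(x,-)$.
\item Choose a point $y$ already present in the cell of $x$. Replace the pair $\{(y,+),j\}$ which contains $(y,+)$ by the two pairs $\{(y,+),(x,-)\}$ and $\{(x,+),j\}$.
\end{itemize}
The partner of $(x,-)$ shows which choice was made, so each step can be undone. Thus the final matching on $X$ determines both the matching on $Y$ and the sequence of choices.

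If a cell has $N$ points, $k$ of them in $I$, the number of choices in it is $N!/(N-k)!\ge(N/e)^k$. So there are at least $(4e\alpha)^{-|I|}$ sequences of choices, and their list does not depend on the matching.

\smallskip
\emph{Comparison of the weights.} Fix a sequence of choices. Let $Y'\subset Y$ be the set of points of $Y$ chosen at some step, so that $|Y'|\le|I|$. The final matching has two kinds of pairs.

There are $|I|$ new pairs. Each joins legs of opposite signs in the same cell, so it has weight at least $e^{-C}$.

The other pairs are the original ones, except that for $y\in Y'$ the leg $(y,+)$ has been replaced by a leg $(x,+)$ in the same cell. The factor $h$ in \eqref{eq:pairweight} is not affected. By \eqref{eq:compare}, the weight of a pair which contained such a leg $(y,+)$ is multiplied by at least $e^{-C(1+r_y)}$.

Hence the weight of the matching is multiplied by at least
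\[
\exp\Big[-C|I|-C\sum_{y\in Y'}r_y\Big].
\]
Average over $\IQ_Y$, use Jensen's inequality and \eqref{eq:short}, and sum over the sequences of choices. We obtain
\[
\eps^{-|I|}=\frac{Z_X(h)}{Z_Y(h)}\ge\Big(\alpha^{-1}e^{-C(1+\sqrt{\log K})}\Big)^{|I|}.
\]
Therefore $\log K\le C(1+\sqrt{\log K})$, and $K$ is bounded by an absolute constant.
\end{proof}

\begin{proof}[Proof of Theorem A]
If $L<\alpha^{-1/2}$, then $\alpha<1$ and all cycle lengths and distances are at most $2/\alpha$. Since $(2/\alpha)^{\alpha}$ is bounded, both estimates then hold for $C$ large. So assume $L\ge\alpha^{-1/2}$ and denote $\beta=\min(\alpha,1)$.

By Propositions~\ref{prop:dom}$(i)$ and \ref{prop:removal}, the removal condition holds for all $h$ with $\eps=C\beta$. By \eqref{eq:compare},
\[
\sum_yW_{xy}\le C\beta^{-1},\qquad\sum_yW_{xy}d(x,y)^2\le C\beta^{-2}.
\]
Apply Lemma~\ref{lem:log} with $\rho_x=1+d(x,o)$ and $R\ge2$. It gives
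\[
a_o=\delta\log R,\qquad3\eps\cD(a)\le C_1\delta^2\beta^{-1}\log R,\qquad\eps\cM(a)\le CR^3,
\]
where we may assume $C_1\ge4$. Take $\delta=\beta/C_1$, so that
\[
-2a_o+3\eps\cD(a)\le-\delta\log R.
\]
For $n\ge8$, the choice $R=n^{1/3}$ in \eqref{eq:C2eps} gives $\nu_X(n)\le Cn^{-\delta/3}$. For $n<8$ this bound is trivial.

Finally, take $o=x$ and $R=1+d(x,y)$. Then $a_y=0$, and Proposition~\ref{prop:main}$(2)$ gives $\pr\{x\leftrightarrow y\}\le2R^{-\delta}$.
\end{proof}

\begin{remark}
On the torus one may prefer the weights $W'_{xy}=e^{-\alpha d(x,y)^2}$ to the unnormalized periodized weights $W_{xy}\ge W'_{xy}$. Since $\pr\{\pi(x)=y\}\le W_{xy}$,
\[
\frac{\operatorname{per}W'}{\operatorname{per}W}=\expc\prod_x\frac{W'_{x,\pi(x)}}{W_{x,\pi(x)}}\ge1-\sum_{x,y}(W_{xy}-W'_{xy})\ge\frac12
\]
for $L\ge L_0(\alpha)$. So probabilities at most double, and Theorem A holds for $W'$ when $L\ge L_0(\alpha)$.
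\end{remark}

\section{Proof of Theorem B.}\label{sec:B}

We first prove a deterministic estimate. For a locally finite set $\cX\subset\IR^2$ denote
\[
t_x=\sum_{y\in\cX}\big(1+|x-y|^2\big)e^{-\alpha|x-y|^2},\qquad
T(z,r)=\sum_{x\in\cX,\ |x-z|\le r}t_x.
\]
Call $o\in\cX$ \emph{$(K,n)$-regular} if $T(o,r)\le Kr^2$ for all $r\ge n^{1/6}$.

\begin{lemma}\label{lem:regular}
Let $K\ge1$ and $n\ge4$. For every finite nonempty $X\subset\cX$,
\[
\nu_X(n)\le16e^{9K}n^{-1/(72K)}+\frac{16}{|X|}\,\#\{o\in X:\ o\text{ is not }(K,n)\text{-regular}\}.
\]
\end{lemma}

\begin{proof}
In \eqref{eq:C2} take $a=0$ if $o$ is not regular. If $o$ is regular, apply Lemma~\ref{lem:log} with
\[
R=n^{1/3},\qquad\rho_x=\max\big(|x-o|,\sqrt R\big),\qquad\delta=\frac1{12K}.
\]
Then $2a_o=\delta\log R$ and $\cM(a)\le R\,T(o,R)\le Kn$. Summation by parts gives
\[
\cD(a)\le2\delta^2\Big[\frac{T(o,R)}{R^2}+\int_{\sqrt R}^R\frac{2T(o,r)}{r^3}\,dr\Big]\le2\delta^2K(1+\log R).
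\]
So the exponent in \eqref{eq:C2} is at most $-\frac\delta2\log R+9K$.
\end{proof}

\begin{proof}[Proof of Theorem B]
$(1)$ Take $\cX=X$. Every point is $(K,n)$-regular for some $K=K(\alpha,M)$, so Lemma~\ref{lem:regular} applies.

\smallskip
$(2)$ For $z\in\IZ^2$ let $Q_z=z+[0,1)^2$ and $N_z=|\cX\cap Q_z|$. Since $\expc N_0N_z\le\expc N_0^2$, the number $\tau=\expc\sum_{x\in\cX\cap Q_0}t_x$ is finite. By the ergodic theorem, $T(0,r)/r^2\to\pi\tau$ almost surely.

Put $K_0=4(\pi\tau+1)$. Call $Q_z$ \emph{$n$-bad} if $T(z,r)>K_0r^2$ for some $r\ge n^{1/6}$. Then $\pr\{Q_0\text{ is }n\text{-bad}\}\to0$ as $n\to\infty$. If $Q_z$ is not $n$-bad, every $o\in\cX\cap Q_z$ is $(9K_0,n)$-regular, because $T(o,r)\le T(z,3r)$ for $r\ge1$.

Lemma~\ref{lem:regular} and the ergodic theorem now give, almost surely and for all $n\ge4$,
\begin{equation}\label{eq:erg}
\limsup_{L\to\infty}\nu_{X_L}(n)\le Cn^{-c}+\frac{16\,\expc\big[N_0;\ Q_0\text{ is }n\text{-bad}\big]}{\expc N_0}.
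\end{equation}
The last term tends to zero by dominated convergence.

\smallskip
$(3)$ For a Poisson process, Mecke's formula gives $\expc T(0,r)=\pi\tau r^2$ and $\operatorname{Var}T(0,r)\le Cr^2$. Put $r_j=2^jn^{1/6}$. If $Q_0$ is $n$-bad, then $T(0,r_j)>(\pi\tau+1)r_j^2$ for some $j\ge0$. By Chebyshev's inequality,
\[
\pr\{Q_0\text{ is }n\text{-bad}\}\le C\sum_{j\ge0}r_j^{-2}\le Cn^{-1/3}.
\]
By the Cauchy--Schwarz inequality, the last term in \eqref{eq:erg} is at most $Cn^{-1/6}$.
\end{proof}

\appendix
\section{Completely Positive Kernels.}\label{app}

\begin{lemma}
The following matrices are completely positive.

\smallskip
$(i)$ The Gaussian weights on a finite subset of $\IR^d$ or on a torus.

\smallskip
$(ii)$ The matrices $e^{-\alpha|x-y|^\gamma}$ with $0<\gamma\le2$, and $(1+\alpha|x-y|^2)^{-s}$ with $s>0$, on a finite subset of $\IR^d$.
\end{lemma}

\begin{proof}
The matrices $gg^t$ with $g\ge0$ and $\|g\|=1$ form a compact set and have trace one. So the convex cone which they generate is closed. This cone is the set of matrices \eqref{eq:cp}, and the sum over $u$ there may therefore be replaced by any convergent integral.

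\smallskip
$(i)$ We have
\[
e^{-\alpha|x-y|^2}=\int_{\IR^d}g_x(u)g_y(u)\,du,\qquad g_x(u)=\Big(\frac{4\alpha}\pi\Big)^{d/4}e^{-2\alpha|x-u|^2}.
\]
On a torus, replace $g_x$ by $\sum_kg_{x+Lk}$ and integrate over $[0,L)^d$.

\smallskip
$(ii)$ The functions $e^{-\alpha t^{\gamma/2}}$ and $(1+\alpha t)^{-s}$ are completely monotone in $t$. By Bernstein's theorem, both kernels are mixtures of Gaussian ones.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFGL15} I. Armend\'ariz, P. A. Ferrari, P. Groisman, F. Leonardi, \emph{Finite cycle Gibbs measures on permutations of $\IZ^d$}, J. Stat. Phys. 158 (2015).

\bibitem{BFU17} C. Benassi, J. Fr\"ohlich, D. Ueltschi, \emph{Decay of correlations in 2D quantum systems with continuous symmetry}, Ann. Henri Poincar\'e 18 (2017).

\bibitem{Be14} V. Betz, \emph{Random permutations of a regular lattice}, J. Stat. Phys. 155 (2014).

\bibitem{BU09} V. Betz, D. Ueltschi, \emph{Spatial random permutations and infinite cycles}, Comm. Math. Phys. 285 (2009).

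\bibitem{BR15} M. Biskup, T. Richthammer, \emph{Gibbs measures on permutations over one-dimensional discrete point sets}, Ann. Appl. Probab. 25 (2015).

\bibitem{EP19} D. Elboim, R. Peled, \emph{Limit distributions for Euclidean random permutations}, Comm. Math. Phys. 369 (2019).

\bibitem{Fe53} R. P. Feynman, \emph{Atomic theory of the $\lambda$ transition in helium}, Phys. Rev. 91 (1953).

\bibitem{Fi91} K.-H. Fichtner, \emph{Random permutations of countable sets}, Probab. Theory Related Fields 89 (1991).

\bibitem{GRU07} D. Gandolfo, J. Ruiz, D. Ueltschi, \emph{On a model of random cycles}, J. Stat. Phys. 129 (2007).

\bibitem{Ki54} R. Kikuchi, \emph{$\lambda$ transition of liquid helium}, Phys. Rev. 96 (1954).

\bibitem{LP16} R. Lyons, Y. Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

\bibitem{MN62} M. Marcus, M. Newman, \emph{Inequalities for the permanent function}, Ann. of Math. 75 (1962).

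\bibitem{MS77} O. A. McBryan, T. Spencer, \emph{On the decay of correlations in $SO(n)$-symmetric ferromagnets}, Comm. Math. Phys. 53 (1977).

\bibitem{Su02} A. S\"ut\H{o}, \emph{Percolation transition in the Bose gas II}, J. Phys. A 35 (2002).

\bibitem{Sy69} K. Symanzik, \emph{Euclidean quantum field theory}, in: Local Quantum Theory (R. Jost, ed.), Academic Press, 1969.

\bibitem{TW23} L. Taggi, W. Wu, \emph{Mermin--Wagner theorem for dimers, monomer double-dimers, and spatial random permutations}, preprint.

\bibitem{To93} B. T\'oth, \emph{Improved lower bound on the thermodynamic pressure of the spin $1/2$ Heisenberg ferromagnet}, Lett. Math. Phys. 28 (1993).

\end{thebibliography}

\end{document}
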